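\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\gFS}{\gamma_{\mathrm{FS}}}
\numberwithin{equation}{section}

\begin{document}

\title[Hardy-Sobolev systems up to the Felli-Schneider threshold]{Classification of solutions to cooperative Hardy-Sobolev systems up to the Felli-Schneider threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the positive solutions of cooperative Hardy-Sobolev critical systems in $\R^n$, $n\geq3$, in the whole Felli-Schneider symmetry region. The number of equations is arbitrary and no variational structure is required. Outside the conformally invariant case, every positive solution in the punctured space is radial, with no condition at the origin or at infinity. If the energy is finite near one of these two points, all the components are multiples of the same explicit profile. Symmetry follows from a two-point maximum principle on the cylinder, and synchronization from a minimum principle for the phases of the components.
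\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the critical system
\begin{equation}\tag{$\mathcal S$}\label{S}
\begin{cases}
\displaystyle-\Delta u_i=\gamma_i\frac{u_i}{|x|^2}+\frac{f_i(u)}{|x|^s}&\text{in }\R^n\setminus\{0\},\\[2mm]
u_i>0&\text{in }\R^n\setminus\{0\},
\end{cases}
\qquad i=1,\dots,k,
\end{equation}
where $n\geq3$, $k\geq1$, $0\leq s<2$ and $\gamma_i<\Lambda_n:=\left(\frac{n-2}2\right)^2$. Solutions $u=(u_1,\dots,u_k)$ are of class $C^2(\R^n\setminus\{0\})$. We denote by $p=\frac{2(n-s)}{n-2}$ the Hardy-Sobolev exponent, and we assume throughout that $f:(0,\infty)^k\to(0,\infty)^k$ is a $C^1$ map such that:
\begin{itemize}
\item[$(f_1)$] $f$ is homogeneous of degree $p-1$, and $\partial_jf_i\geq0$ for all $i,j$;
\item[$(f_2)$] for each nonempty $I\subsetneq\{1,\dots,k\}$ there are $i\in I$ and $j\notin I$ with $\partial_jf_i>0$ in $(0,\infty)^k$.
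\end{itemize}
The model is
\begin{equation}\label{model}
f(u,v)=\big(u^{p-1}+\nu\alpha u^{\alpha-1}v^\beta,\ v^{p-1}+\nu\beta u^\alpha v^{\beta-1}\big),\qquad \nu>0,\quad\alpha,\beta>1,\quad\alpha+\beta=p.
\end{equation}

Consider first the single equation
\begin{equation}\label{scalar}
-\Delta u=\gamma\frac u{|x|^2}+\frac{u^{p-1}}{|x|^s}.
\end{equation}
With $\lambda=\sqrt{\Lambda_n-\gamma}$, it has the radial solutions
\begin{equation}\label{bubble}
\mathcal U_\mu(x)=\mu^{\frac{2-n}2}\,\mathcal U\Big(\frac x\mu\Big),\qquad
\mathcal U(x)=\frac{(2p\lambda^2)^{\frac1{p-2}}\,|x|^{\lambda-\frac{n-2}2}}{\big(1+|x|^{(p-2)\lambda}\big)^{\frac2{p-2}}},\qquad\mu>0.
\end{equation}
For $\gamma\geq0$ these are the only positive solutions of finite energy, up to translations if $s=\gamma=0$. This was proved by moving planes by Caffarelli, Gidas and Spruck \cite{CGS}, Chou and Chu \cite{CC} and Terracini \cite{T}. For $\gamma<0$ the potential has the wrong monotonicity for that method. Symmetry can indeed fail: by the works of Catrina and Wang \cite{CW} and of Felli and Schneider \cite{FS}, the ground states are not radial when $s>0$ and $\gamma$ is below
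\begin{equation}\label{FS}
\gFS:=\Lambda_n-\frac{4(n-1)}{p^2-4}.
\end{equation}
Note that $\gFS=0$ for $s=0$ and $\gFS<0$ for $s>0$. Dolbeault, Esteban and Loss \cite{DEL} proved, by integral identities related to a nonlinear flow, that the classification of finite energy solutions holds for all $\gamma\geq\gFS$. The energy assumption has since been removed when the intrinsic dimension $\frac{2p}{p-2}$ is at most $5$, see Ciraolo and Polvara \cite{CP} and also \cite{CMR}. Most of these papers use the Caffarelli-Kohn-Nirenberg form $-\operatorname{div}(|x|^{-2a}\nabla v)=|x|^{-bp}v^{p-1}$, $a<\frac{n-2}2$. It corresponds to $v=|x|^au$, $\gamma=a(n-2-a)$ and $s=(b-a)p$.

We turn to systems, with all $\gamma_i$ equal to $\gamma$. Esposito, L\'opez-Soriano and Sciunzi \cite{ELS} proved that for \eqref{model}, with $s=0$ and $\gamma\geq0$, every positive solution in $D^{1,2}(\R^n)^2$ is \emph{synchronized}, that is, its components are proportional. Zhou and Zou \cite{ZZ} extended this theorem to $0\leq s<2$, still for $\gamma\geq0$, finite energy and two variational equations. They left open whether synchronization holds for $k\geq3$, and for $\gamma<0$ they classified only the ground states. We also refer to \cite{ChenLi} for the case $s=\gamma=0$, to \cite{ChenLin} for singular solutions in that case, and to \cite{BELS} for radial symmetry in a $p$-Laplacian version of the system.

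Our main result covers any number of equations and the entire range $\gamma\geq\gFS$.

\begin{thm}\label{thm:class}
Let $\gamma_1=\dots=\gamma_k=\gamma\in[\gFS,\Lambda_n)$, and let $u$ be a solution to \eqref{S} such that
\begin{equation}\label{oneend}
\int_{B_1}\frac{|u|^p}{|x|^s}\,dx<\infty\qquad\text{or}\qquad\int_{\R^n\setminus B_1}\frac{|u|^p}{|x|^s}\,dx<\infty.
\end{equation}
Then
$$u(x)=\big(c_1\,\mathcal U_\mu(x-x_0),\dots,c_k\,\mathcal U_\mu(x-x_0)\big),$$
where $\mu>0$, $c\in(0,\infty)^k$ solves $f(c)=c$, and $x_0=0$ unless $s=\gamma=0$.
\end{thm}

\begin{rem}
The theorem applies to every positive weak solution in $H^1_{loc}(\R^n)^k$. Such a solution satisfies \eqref{oneend} by the Hardy-Sobolev inequality. Away from the origin it is locally bounded (apply the Brezis-Kato lemma to $\sum u_i$) and its components are locally bounded away from zero (by the weak Harnack inequality), so it is $C^2$. Thus Theorem \ref{thm:class} contains \cite[Theorem 1.1]{ELS} and \cite[Theorem 1.1]{ZZ}. The nonlinearities $f_i=\sum_j\kappa_{ij}u_i^{\alpha_{ij}-1}u_j^{\beta_{ij}}$ of \cite{ZZ} satisfy $(f_1)$ and $(f_2)$, so the question raised there has a positive answer.
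\end{rem}

\begin{rem}
The threshold is optimal for each $s\in(0,2)$. If $\gamma<\gFS$, $f(c)=c$, and $U$ is a nonradial ground state of \eqref{scalar}, then $cU$ is a nonradial solution to \eqref{S} of finite energy. Condition \eqref{oneend} cannot be dropped either, because of the solution $\lambda^{\frac2{p-2}}|x|^{-\frac{n-2}2}c$.
\end{rem}

The core of the proof is the following symmetry result. It allows different Hardy coefficients and arbitrary behavior at the origin and at infinity.

\begin{thm}\label{thm:sym}
Let $\gamma_1,\dots,\gamma_k\in[\gFS,\Lambda_n)$, and let $u$ be any solution to \eqref{S}. Then $u$ is radially symmetric about the origin, unless $s=\gamma_1=\dots=\gamma_k=0$ and $u=c\,\mathcal U_\mu(\cdot-x_0)$ with $f(c)=c$.
\end{thm}

For $k=1$ we obtain a proof of the theorem of \cite{DEL}, for $n\geq3$, that relies on the maximum principle. It needs no energy assumption, whatever the intrinsic dimension. As far as we know, in the full range $\gamma\geq\gFS$ both theorems are new even for a single equation.

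We now outline the three parts of the argument.

\subsection{The symmetry result}
For $s=0$ we use moving spheres, as in \cite{LZ,JLX}, and this part is classical. For $s>0$ we pass to the cylinder $\R\times\Sp^{n-1}$ and bound the ratio of the values of $u_i$ at two arbitrary points by a family of barriers. Doubling the variables and coupling the two points by a reflection is an idea that we take from Ishii and Lions \cite{IL} and from Andrews and Clutterbuck \cite{AC}. Here the two points move with different speeds, as a point and its Kelvin image do, and this makes the nonlinearity drop out. The main difficulty is to find barriers that work down to $\gFS$. They are given in Proposition \ref{prop:barrier}.

\subsection{The asymptotic analysis}
For radial solutions, a Riccati equation bounds the logarithmic derivatives of the components. Under \eqref{oneend} we deduce their rate of convergence at one end of the cylinder.

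\subsection{The classification result}
To each component we attach a phase. It is the center of the scalar profile that has the same logarithmic derivative at the given point. The phases solve a linear cooperative system, and a minimum principle shows that they all equal one constant. This replaces the study of the quotient of two components in \cite{ELS,ZZ}.

\section{Radial symmetry, proof of Theorem \ref{thm:sym}}\label{sec2}

Set $m=n-1\geq2$ and $w_i(t,\theta)=e^{\frac{n-2}2t}u_i(e^t\theta)$. Then \eqref{S} becomes
\begin{equation}\label{cyl}
-\Delta w_i+(\Lambda_n-\gamma_i)w_i=f_i(w)\qquad\text{on }\mathcal C=\R\times\Sp^m.
\end{equation}
The case $s=0$ is treated at the end of the section. Until then \emph{we assume $s>0$}, and we put
$$\sigma=\frac2{p-2},\qquad\omega=\sqrt{\frac m{2\sigma+1}},\qquad\varepsilon=1-\omega^2,\qquad\delta=2\sigma-(m-1).$$
Since $p<\frac{2n}{n-2}$, we have $\delta>0$ and $0<\varepsilon<1$. Moreover
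\begin{equation}\label{param}
\omega^2\delta=m\varepsilon,\qquad2\sigma\omega^2=m-1+\varepsilon,\qquad\Lambda_n-\gamma_i\leq\sigma^2\omega^2,
\end{equation}
the last inequality being exactly $\gamma_i\geq\gFS$. The functions $\ell_i=-\frac1\sigma\log w_i$ satisfy
\begin{equation}\label{ell}
\sigma\Delta\ell_i-\sigma^2|\nabla\ell_i|^2+\Lambda_n-\gamma_i=V_i:=\frac{f_i(w)}{w_i}.
\end{equation}

For two points $X=(t,\theta)$ and $Y=(t',\theta')$ of $\mathcal C$ we write
$$\tau=t-t',\qquad d=\operatorname{dist}(\theta,\theta')\in[0,\pi],\qquad q=1-\theta\cdot\theta'=1-\cos d.$$
Take a great circle through $\theta$ and $\theta'$, on which these points have arclength coordinates $\phi,\phi'$ with $\phi-\phi'=d$. A function $B(t,t',q)$ is then also a function of $(t,\phi;t',\phi')\in\R^2\times\R^2$, through $q=1-\cos(\phi-\phi')$. Given $h\geq0$ and an orthonormal basis $\e,\e^\perp$ of $\R^2$, let $D_1$ and $D_2$ be the derivatives along the constant vectors
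$$\big(e^{h/2}\e,\,-e^{-h/2}\e\big)\qquad\text{and}\qquad\big(e^{h/2}\e^\perp,\,e^{-h/2}\e^\perp\big).$$

\begin{lem}\label{lem:two}
Suppose that $\max_j\big(\ell_j(X)-\ell_j(Y)\big)-B(t,t',q)$ has a local maximum at a pair $(X,Y)$ near which $B$ is $C^2$. Suppose also that $h:=\max_j(\ell_j(X)-\ell_j(Y))\geq0$ at this pair. Then, there, for every $\e$,
\begin{equation}\label{two}
\begin{split}
0\leq{}&D_1^2B+D_2^2B+2(m-1)B_q(\cosh h\cos d-1)\\
&-\sigma\big(e^h|\nabla_XB|^2-e^{-h}|\nabla_YB|^2\big)+2\sigma\omega^2\sinh h.
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Choose $i$ with $h=\ell_i(X)-\ell_i(Y)$. Then $w_j(Y)\leq e^{\sigma h}w_j(X)$ for all $j$, with equality for $j=i$. By $(f_1)$ and $\sigma(p-2)=2$ we get $V_i(Y)\leq e^{2h}V_i(X)$. Also $\nabla\ell_i(X)=\nabla_XB$ and $\nabla\ell_i(Y)=-\nabla_YB$. Hence \eqref{ell} and \eqref{param} give
\begin{equation}\label{two1}
0\leq e^h\Delta\ell_i(X)-e^{-h}\Delta\ell_i(Y)-\sigma\big(e^h|\nabla_XB|^2-e^{-h}|\nabla_YB|^2\big)+2\sigma\omega^2\sinh h.
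\end{equation}
Now move $X$ and $Y$ along geodesics, with speeds $e^{h/2}$ and $e^{-h/2}$, in $m+1$ ways. The first two are those of $D_1$ and $D_2$. In each of the others, $\theta$ and $\theta'$ both start in the direction of one vector of an orthonormal basis of the subspace of $\R^{m+1}$ orthogonal to the great circle. Along such a motion, with parameter $r$,
$$q(r)=1-\cos(e^{h/2}r)\cos(e^{-h/2}r)\cos d-\sin(e^{h/2}r)\sin(e^{-h/2}r),$$
so $q'(0)=0$ and $q''(0)=2(\cosh h\cos d-1)$. The initial directions form orthonormal bases at $X$ and at $Y$. Summing the $m+1$ second order conditions for a maximum of $\ell_i(X)-\ell_i(Y)-B$, we find
$$e^h\Delta\ell_i(X)-e^{-h}\Delta\ell_i(Y)\leq D_1^2B+D_2^2B+2(m-1)B_q(\cosh h\cos d-1).$$
Together with \eqref{two1}, this is \eqref{two}.
\end{proof}

When $B$ depends only on $(\tau,q)$, let $\nabla B$ and $\nabla^2B$ be its gradient and Hessian in the variables $(\tau,d)\in\R^2$. Take for $\e$ an eigenvector of the least eigenvalue of $\nabla^2B$. The right-hand side of \eqref{two} then equals $2\mathcal E[B](h)$, where
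\begin{equation}\label{E}
\begin{split}
\mathcal E[B](h):={}&(\cosh h-1)\operatorname{tr}\nabla^2B+2\lambda_{\min}(\nabla^2B)\\
&+(m-1)B_q(\cosh h\cos d-1)-\sigma\sinh h\,\big(|\nabla B|^2-\omega^2\big).
\end{split}
\end{equation}

A first use of Lemma \ref{lem:two} yields the a priori bound that replaces all energy assumptions. For a single equation, bounds of this type go back to \cite{GS,BVV}.

\begin{lem}\label{lem:apriori}
There is $C>0$ such that $|\nabla\ell_i|\leq C$ and $|\ell_i(X)-\ell_i(Y)|\leq\omega|\tau|+C$ for all $i$ and all $X,Y\in\mathcal C$.
\end{lem}

\begin{proof}
Since $\delta>0$, we can fix $\vartheta\in(0,1)$ with $c_0:=\min\{1-\vartheta,\ 2\sigma\vartheta-(m-1)\}>0$. Fix also $r_0\in(0,1]$ with $\sigma\omega^2r_0^2\leq16\vartheta c_0$. Let $t_0\in\R$, and write
$$r=\sqrt{\tau^2+d^2},\qquad\varrho=\frac r{r_0},\qquad\zeta=1-(t'-t_0)^2.$$
Let $K$ be the maximum of
$$\zeta\,\Big(\frac{1-\varrho}\varrho\Big)^\vartheta\sinh\frac{\ell_i(X)-\ell_i(Y)}2$$
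over all $i$ and over the compact set $\{r\leq r_0,\ |t'-t_0|\leq1\}$. The expression extends continuously by zero to $r=0$, because $\vartheta<1$. We claim that $K$ is bounded in terms of $n$ and $p$ only.

Assume $K\geq1$. The maximum is attained where $0<\varrho<1$ and $\zeta>0$. At that pair Lemma \ref{lem:two} applies with
$$B=2\operatorname{arsinh}e^\psi,\qquad\psi=\log K+\vartheta\log\frac\varrho{1-\varrho}-\log\zeta,\qquad h=B.$$
(Recall that $d^2$ is a smooth function of $q$ for $q<2$.) Put $S=\sinh\frac h2=e^\psi$, $T=\tanh\frac h2$ and $\Gamma=\frac1{r(1-\varrho)}\geq\frac4{r_0}$. Then $\psi_r=\vartheta\Gamma$ and $\Gamma_r=(2\varrho-1)\Gamma^2$. The first derivatives of $B$ are $2T$ times those of $\psi$, and
$$D_l^2B=2T\Big(D_l^2\psi+\frac{(D_l\psi)^2}{1+S^2}\Big),\qquad l=1,2.$$
With $\e=(\tau,d)/r$ we have
$$D_1r=2\sqrt{1+S^2},\qquad D_1^2r=D_2r=0,\qquad D_2^2r=\frac{4S^2}r,\qquad2r_q(\cosh h\cos d-1)\leq\frac{4S^2}r.$$
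The last inequality follows from $r_q=\frac d{r\sin d}$ and $d\cot d\leq1\leq\frac d{\sin d}$.

Divide \eqref{two} by $2T$. Each derivative falling on $\log\zeta$ carries a factor $e^{-h/2}$, and $e^{-h/2}\sqrt{1+S^2}\leq1$. We obtain
\begin{align*}
0\leq{}&4\vartheta\Gamma^2\Big\{2\varrho-1+\vartheta+S^2\big[2\varrho-1+m(1-\varrho)-2\sigma\vartheta\big]\Big\}\\
&+2\sigma\omega^2(1+S^2)+C\Big(\frac\Gamma\zeta+\frac1{\zeta^2}\Big).
\end{align*}
As $m\geq2$, the quantity in braces is at most $2\varrho-c_0(1+S^2)$. By the choice of $r_0$, we have $2\sigma\omega^2\leq2\vartheta c_0\Gamma^2$. Finally $S\geq K\varrho/\zeta$, so that $\varrho\leq S/K$ and $1/\zeta\leq S\Gamma/K$. Therefore
$$0\leq\Gamma^2(1+S^2)\Big(-2\vartheta c_0+\frac CK\Big),$$
and the claim follows.

Since $t_0$ is arbitrary, $w_i(Y)\leq Cw_i(X)$ for all $i$ whenever $r\leq r_0/2$. By $(f_1)$, also $f_i(w(Y))\leq Cf_i(w(X))$ for such pairs. Test \eqref{cyl} with a cut-off function $\varphi\geq0$ of fixed shape, supported in the ball of radius $r_0/2$ about $X$. This gives
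$$f_i(w(X))\leq C\int f_i(w)\varphi=C\int w_i\big(-\Delta\varphi+(\Lambda_n-\gamma_i)\varphi\big)\leq Cw_i(X).$$
Thus $|\Delta w_i|\leq Cw_i$ on $\mathcal C$, and the interior gradient estimate yields $|\nabla w_i|\leq Cw_i$.

The average $\bar w_i(t)$ of $w_i(t,\cdot)$ over $\Sp^m$ satisfies $\bar w_i''\leq\sigma^2\omega^2\bar w_i$. So $z=-\bar w_i'/\bar w_i$ satisfies $z'\geq z^2-\sigma^2\omega^2$ on $\R$. This forces $|z|\leq\sigma\omega$, since otherwise $z$ would blow up in finite forward or backward time. As $w_i$ is comparable with $\bar w_i$, the second estimate follows.
\end{proof}

We now define the barriers. For $A>0$ let $H=H_A\geq0$ be given by
\begin{equation}\label{barrier}
\begin{gathered}
\cosh H=F=F_A:=1+P+Q,\\
P=\Big(1+\frac A{\omega^2}\Big)(\cosh\omega\tau-1),\qquad Q=Aq+\kappa q^2,\qquad\kappa=\frac{\varepsilon A^2}{2(m+A)}.
\end{gathered}
\end{equation}
The formula is suggested by the conformal case $s=\gamma=0$, where $\omega=1$ and $\kappa=0$. There $H_A$ is the supremum of $\ell(X)-\ell(Y)$ over the bubbles $\mathcal U_\mu(\cdot-x_0)$ with $|x_0|^2=A\mu^2$. The correction $\kappa q^2$ is needed near antipodal pairs.

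\begin{prop}\label{prop:barrier}
For $A$ in a compact subset of $(0,\infty)$, there is $c>0$ such that
$$\mathcal E[H](H)\leq-c\tanh\frac H2\qquad\text{whenever }(\tau,d)\neq(0,0).$$
\end{prop}

\begin{proof}
Set
$$M=\sinh H\,\nabla^2H=\nabla^2F-\frac F{F^2-1}\nabla F\otimes\nabla F,\qquad J=|\nabla F|^2-\omega^2(F^2-1).$$
Then
$$\mathcal T:=\sinh H\;\mathcal E[H](H)=(F-1)\operatorname{tr}M+2\lambda_{\min}(M)+(m-1)Q_q(F\cos d-1)-\sigma J,$$
and we must show that $\mathcal T\leq-c(F-1)=-c(P+Q)$. By continuity we may assume $\tau\neq0$ and $0<d<\pi$.

\medskip
\noindent\emph{Step 1: Elementary relations.} Let
$$E_1=\frac{P_\tau^2}P,\qquad E_2=\frac{Q_d^2}Q=\frac{(2-q)(A+2\kappa q)^2}{A+\kappa q},\qquad\rho=\kappa q(2-q),\qquad\chi=\kappa q^2\,\frac{A+2\kappa}{A+\kappa q}.$$
Using $\cos d=1-q$ and $\sin^2d=q(2-q)$, one finds
\begin{equation}\label{id}
\begin{aligned}
P_{\tau\tau}&=\omega^2P+\omega^2+A,&\qquad E_1&=\omega^2P+2(\omega^2+A),\\
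Q_{dd}&=A-Q+3\rho,&E_2&=2A-Q+3\rho+\chi,\\
Q_q\cos d&=A-Q+\rho,&qQ_q&=Q+\kappa q^2.
\end{aligned}
\end{equation}
We shall also use the bounds
\begin{equation}\label{bounds}
\rho\leq\kappa,\qquad\chi\geq\kappa q^2,\qquad QE_2\geq A^2q(2-q),\qquad Q+E_2\leq2A+6\kappa,\qquad\frac{E_2\chi}Q\leq3\kappa.
\end{equation}
The first three are clear. The fourth holds because $\chi\leq2\kappa q$, whence $3\rho+\chi\leq\kappa q(8-3q)\leq6\kappa$. For the last one, note that $2\kappa\leq A$ and that $3A(A+2y)^2\leq4(A+y)^3$ for $y\geq0$. Thus
$$\frac{E_2\chi}Q=\rho\,\frac{(A+2\kappa)(A+2\kappa q)^2}{(A+\kappa q)^3}\leq\frac83\rho.$$

\medskip
\noindent\emph{Step 2: Choice of the direction.} Define $M_1=P_{\tau\tau}-\frac F{F+1}E_1$ and $M_2=Q_{dd}-\frac F{F+1}E_2$. By \eqref{id},
$$(F+1)M_1=-A(F-1)-\omega^2Q,\qquad(F+1)M_2=-A(F-1)-Q+3\rho-F\chi.$$
Hence
\begin{equation}\label{Theta}
\Theta:=M_1-M_2=\frac{\varepsilon Q-3\rho+F\chi}{F+1}\leq\frac{\varepsilon Q}{Q+2}+\chi.
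\end{equation}
We test $M$ on $\xi=(P/P_\tau,\,Q/Q_d)$. We have $\xi_1^2=P/E_1$, $\xi_2^2=Q/E_2$ and $\nabla F\cdot\xi=F-1=E_1\xi_1^2+E_2\xi_2^2$. It follows that $M\xi\cdot\xi=M_1\xi_1^2+M_2\xi_2^2$. Since $E_1\geq2\omega^2(1+A)$, we get
\begin{equation}\label{weight}
\lambda_{\min}(M)\leq M_2+g\,\Theta,\qquad g:=\frac{\xi_1^2}{|\xi|^2}\leq\frac{\xi_1^2}{\xi_2^2}\leq\frac{PE_2}{2\omega^2(1+A)Q}.
\end{equation}
Moreover $(F-1)\operatorname{tr}M=QP_{\tau\tau}+PQ_{dd}+PM_1+QM_2$. By \eqref{id}, the three parts of $\mathcal T$ therefore satisfy
\begin{align*}
(F-1)\operatorname{tr}M+2\lambda_{\min}(M)&\leq QP_{\tau\tau}+PQ_{dd}+(F+1)M_2+(P+2g)\Theta\\
&=(1+P)(3\rho-\varepsilon Q)-F\chi+(P+2g)\Theta,\\
Q_q(F\cos d-1)&=(P+Q)(A+\rho)-Q(1+P)-Q^2-\kappa q^2,
\end{align*}
and
\begin{equation}\label{J}
J=2AP+QE_2-2\omega^2Q(1+P)-\omega^2Q^2.
\end{equation}
When we add them, the coefficient of $Q(1+P)$ is $-\varepsilon-(m-1)+2\sigma\omega^2$, which vanishes by \eqref{param}. This is where the value of $\gFS$ enters. In the remaining terms we insert $2\sigma=m-1+\delta$, $2\sigma\omega^2=m-1+\varepsilon$ and $A+\rho-\frac12(Q+E_2)=-\frac12(\rho+\chi)$. The result is $\mathcal T\leq\mathcal T_0+\mathcal T_1$, where
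\begin{align*}
\mathcal T_0&=3\rho-(1+Q)\chi-(m-1)\kappa q^2-\frac{m-1}2Q(\rho+\chi)-\frac\delta2QE_2+\frac\varepsilon2Q^2,\\
\mathcal T_1&=P\big((m+2)\rho-\chi-\delta A\big)+(P+2g)\Theta.
\end{align*}

\medskip
\noindent\emph{Step 3: Estimate of $\mathcal T_0$.} By \eqref{bounds},
$$\mathcal T_0\leq\Big(3\kappa-\frac\delta2A^2\Big)q(2-q)-\kappa q^2\Big(m+\frac{m+1}2Q\Big)+\frac\varepsilon2Q^2.$$
The definition of $\kappa$ gives $\frac\delta2A^2=\frac m{\omega^2}\kappa(m+A)\geq\kappa(4+2A)$. Since $Q^2\leq A^2q^2+2\kappa q^2Q$, it also gives $\frac\varepsilon2Q^2\leq\kappa q^2(m+A+\varepsilon Q)$. As $\frac{m+1}2-\varepsilon\geq\frac12+\omega^2$, we arrive at
$$\mathcal T_0\leq-\kappa(1+2A)q(2-q)+\kappa q^2\Big(A-\frac Q2\Big)-\kappa\omega^2q^2Q.$$
From $Q\geq Aq$ and $q\leq2$ we have $q^2(A-\frac Q2)\leq Aq(2-q)$. Consequently
$$\mathcal T_0\leq-\kappa q\big(2-q+\omega^2Aq^2\big)\leq-cQ.$$

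\medskip
\noindent\emph{Step 4: Estimate of $\mathcal T_1$.} We use \eqref{bounds}, \eqref{Theta} and \eqref{weight}, together with $\omega^2\leq1$ and $m+2\leq2m$. They give
$$\frac{\omega^2\mathcal T_1}P\leq-m\varepsilon A+2m\kappa+\frac1{1+A}\Big(\varepsilon\,\frac{(1+A)Q+E_2}{Q+2}+\frac{E_2\chi}Q\Big).$$
By \eqref{bounds} again, $(1+A)Q+E_2\leq(A+3\kappa)(Q+2)$. Hence
$$\frac{\omega^2\mathcal T_1}P\leq-m\varepsilon A+2m\kappa+\frac{\varepsilon A+6\kappa}{1+A}=\frac{\varepsilon A}{m+A}\Big(\frac{m+4A}{1+A}-m^2\Big).$$
The last expression is negative because $m\geq2$. So $\mathcal T_1\leq-cP$. The constants in Steps 3 and 4 are locally uniform in $A$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym} for $s>0$]
Consider
$$\mathcal A=\big\{A>0:\ \ell_i(X)-\ell_i(Y)\leq H_A\ \text{ for all $i$ and all }X,Y\in\mathcal C\big\}.$$

\noindent\emph{Step 1: $\mathcal A$ is not empty.} Apply the first estimate of Lemma \ref{lem:apriori} for $|\tau|\leq1$ and the second for $|\tau|\geq1$. We get
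$$\cosh\big(\ell_i(X)-\ell_i(Y)\big)-1\leq C(\cosh\omega\tau-1+q).$$
So every large $A$ belongs to $\mathcal A$.

\medskip
\noindent\emph{Step 2: $\inf\mathcal A=0$.} Suppose that $A_*=\inf\mathcal A>0$. By continuity $A_*\in\mathcal A$. Let $A\in[A_*/2,A_*)$, and write $H=H_A$, $F=F_A$ and $H_*=H_{A_*}$. The constants $c,C$ below do not depend on $A$. Since $\kappa$ increases with $A$, we have $0\leq F_{A_*}-F\leq C(A_*-A)(F-1)$. By the convexity of $\cosh$,
\begin{equation}\label{gap}
0\leq H_*-H\leq C(A_*-A)\tanh\frac H2.
\end{equation}
Let $(\tau,d)\neq(0,0)$. Using the formula for $M$, we compute
$$\partial_h\mathcal E[H](h)=\frac{\sinh h}{\sinh H}\Big(\operatorname{tr}\nabla^2F-\omega^2F-\frac{FJ}{F^2-1}+(m-1)Q_q\cos d\Big)-\sigma\frac{J\cosh h}{F^2-1}.$$
Here $\operatorname{tr}\nabla^2F-\omega^2F$ is bounded by \eqref{id}, and $|J|\leq C(F-1)$ by \eqref{J}. For $h\in[H,H_*]$, \eqref{gap} gives $\sinh h\leq C\sinh H$ and $\cosh h\leq CF$. So $|\partial_h\mathcal E[H]|\leq C$ on this interval. By Proposition \ref{prop:barrier} and \eqref{gap}, we can fix $A<A_*$ so close to $A_*$ that
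\begin{equation}\label{strict}
\mathcal E[H](h)\leq-\frac c2\tanh\frac H2\qquad\text{for all }h\in[H,H_*]\text{ and }(\tau,d)\neq(0,0).
\end{equation}

Since $A\notin\mathcal A$, there are $\eta>0$ and $\eta_0>0$ such that, for all small $\eta'>0$, the function
$$\Phi(X,Y)=\max_i\big(\ell_i(X)-\ell_i(Y)\big)-(1+\eta)H-\eta'\sqrt{1+(t')^2}$$
has supremum at least $\eta_0$. On the other hand $A_*\in\mathcal A$, so \eqref{gap} yields
$$\Phi\leq C\tanh\frac H2-\eta H-\eta'|t'|.$$
Thus $\Phi$ attains its maximum. At a maximum point, $H$ lies in a compact subset of $(0,\infty)$ independent of $\eta'$, and $h=\max_i(\ell_i(X)-\ell_i(Y))\in[H,H_*]$. Lemma \ref{lem:two} gives
$$0\leq\mathcal E[(1+\eta)H](h)+O(\eta')\leq(1+\eta)\,\mathcal E[H](h)+O(\eta').$$
The second inequality is read off from \eqref{E}, since $(1+\eta)^2|\nabla H|^2-\omega^2\geq(1+\eta)(|\nabla H|^2-\omega^2)$. For small $\eta'$ this contradicts \eqref{strict}.

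\medskip
\noindent\emph{Step 3: Conclusion.} Letting $A\to0$ in $\mathcal A$, we obtain $\ell_i(X)-\ell_i(Y)\leq\omega|\tau|$ for all $X,Y$. The choice $\tau=0$ shows that $\ell_i$ does not depend on $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym} for $s=0$]
Now all $\gamma_i$ are nonnegative, and we follow \cite{LZ,JLX}. For $y\neq0$, $0<R<|y|$ and $|x-y|\geq R$, put
$$x^*=y+\frac{R^2(x-y)}{|x-y|^2},\qquad u^{y,R}(x)=\Big(\frac R{|x-y|}\Big)^{n-2}u(x^*).$$
For $|x-y|>R$ and $x\neq0$ we have
\begin{equation}\label{kelvin}
-\Delta u_i^{y,R}=\frac{\gamma_iR^4}{|x-y|^4|x^*|^2}\,u_i^{y,R}+f_i(u^{y,R}),\qquad\frac{R^4}{|x-y|^4|x^*|^2}<\frac1{|x|^2}.
\end{equation}
The inequality comes from $|x-y|^2|x^*|^2-R^2|x|^2=(|y|^2-R^2)(|x-y|^2-R^2)$. Recall also that, for $r<|y|$, a positive superharmonic function in $\{|x-y|\geq r\}\setminus\{0\}$ is bounded below by $c|x-y|^{2-n}$.

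For small $R$ we have $u^{y,R}\leq u$ componentwise. Near $y$ this holds because $r^{\frac{n-2}2}u_i(y+r\theta)$ is increasing for small $r$. Away from $y$ it follows from the lower bound just recalled. Let $\bar R=\bar R(y)\in(0,|y|]$ be the largest number such that $u^{y,R}\leq u$ for all $R<\bar R$.

Suppose first that $\bar R(y)=|y|$ for all $y\neq0$. Letting $R\to|y|$, and then $y\to\infty$ along a ray, we find that $u(x)\geq u(x-2(x\cdot\theta)\theta)$ whenever $|\theta|=1$ and $x\cdot\theta<0$. Hence $u$ is radial.

Suppose now that $\bar R<|y|$ for some $y$. By \eqref{kelvin} and $(f_1)$, the functions $W_i=u_i-u_i^{y,\bar R}\geq0$ are superharmonic in $\{|x-y|>\bar R\}\setminus\{0\}$. Assume that they are all positive. By Hopf's lemma and continuity, there is $\eta>0$ such that $u_i-u_i^{y,R}$ increases along the rays from $y$ for $\bar R\leq R\leq|x-y|\leq\bar R+\eta$. For $|x-y|\geq\bar R+\eta$ we have $W_i\geq c|x-y|^{2-n}$, while $|u^{y,R}-u^{y,\bar R}|\leq C(R-\bar R)|x-y|^{2-n}$. So $u^{y,R}\leq u$ for $R$ slightly larger than $\bar R$, a contradiction.

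Thus $I=\{i:W_i\equiv0\}$ is not empty, and $W_j>0$ for $j\notin I$. For $i\in I$, \eqref{kelvin} gives $\gamma_i=0$ and $f_i(u)=f_i(u^{y,\bar R})$. By $(f_2)$, $I$ contains all indices. Therefore all $\gamma_i$ vanish, $u$ extends to a positive $C^2$ solution in $\R^n$, and $|x|^{n-2}u_i(x)\to L_i\in(0,\infty)$ as $|x|\to\infty$.

We can now repeat the argument at every $y\in\R^n$, with no upper restriction on $R$. The inequality $u^{y,R}\leq u$ implies $R^{n-2}u_i(y)\leq L_i$. So the critical radius $\bar R(y)$ is finite, and as above $u=u^{y,\bar R(y)}$. This gives $u_i(y)=L_i\bar R(y)^{2-n}$ for all $i$, so the components are proportional. A multiple of $u_1$ then solves $-\Delta U=U^{\frac{n+2}{n-2}}$ in $\R^n$. By \cite{CGS}, every positive $C^2$ solution of this equation is of the form $\mathcal U_\mu(\cdot-x_0)$. Hence $u=c\,\mathcal U_\mu(\cdot-x_0)$, and the system gives $f(c)=c$.
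\end{proof}

\section{Asymptotic behavior of radial solutions}\label{sec3}

From now on $s\in[0,2)$, all $\gamma_i$ equal $\gamma$, and $u$ is a radial solution satisfying \eqref{oneend}. Then $w=w(t)$ solves
\begin{equation}\tag{$\mathcal R$}\label{R}
-w_i''+\lambda^2w_i=f_i(w),\qquad w_i>0\qquad\text{in }\R.
\end{equation}
After replacing $t$ by $-t$ if necessary, \eqref{oneend} reads
\begin{equation}\label{left}
\int_{-\infty}^0|w|^p\,dt<\infty.
\end{equation}
The logarithmic derivatives $z_i=-w_i'/w_i$ satisfy
\begin{equation}\label{riccati}
z_i'=z_i^2-\lambda^2+V_i,\qquad V_i=\frac{f_i(w)}{w_i}>0.
\end{equation}

\begin{prop}\label{prop:asym}
Let $w$ satisfy \eqref{R} and \eqref{left}. Then $|z_i|<\lambda$ in $\R$, and
$$\lambda+z_i(t)\leq Ce^{(p-2)\lambda t}\qquad\text{for }t\leq0.$$
\end{prop}

\begin{proof}
As in Lemma \ref{lem:apriori}, \eqref{riccati} implies $|z_i|\leq\lambda$. At a point where equality holds we would have $0=z_i'=V_i$. So $|z_i|<\lambda$, and in particular $w_i\geq ce^{\lambda t}$ for $t\leq0$. Since $\log w_i$ is Lipschitz, \eqref{left} gives $w\to0$ as $t\to-\infty$.

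Let $v=\sum_iw_i$. By $(f_1)$, $f_i(w)\leq Cv^{p-1}$. Fix $\lambda'\in(\frac\lambda{p-1},\lambda)$. Near $-\infty$ we have $v''\geq(\lambda')^2v$ and $v\to0$. By comparison, $v\leq Ce^{\lambda't}$ for $t\leq0$. Integrating the identity $\big(e^{\lambda t}w_i(\lambda+z_i)\big)'=e^{\lambda t}f_i(w)$, we obtain
\begin{equation}\label{rate}
\lambda+z_i(t)=\frac{e^{-\lambda t}}{w_i(t)}\int_{-\infty}^te^{\lambda r}f_i(w(r))\,dr\leq Ce^{((p-1)\lambda'-\lambda)t}\qquad\text{for }t\leq0.
\end{equation}
Hence $\lambda+z_i=-\big(\log(e^{-\lambda t}w_i)\big)'$ is integrable near $-\infty$, and so $v\leq Ce^{\lambda t}$ for $t\leq0$. We may therefore take $\lambda'=\lambda$ in \eqref{rate}.
\end{proof}

\section{Synchronization and classification of solutions}\label{sec4}

Put $n_{ij}=w_j\,\partial_jf_i(w)/w_i\geq0$. Euler's identity gives $\sum_jn_{ij}=(p-1)V_i$, and therefore
$$V_i'=-(p-2)z_iV_i+\sum_jn_{ij}(z_i-z_j).$$
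Differentiating \eqref{riccati} and eliminating $V_i$, we find
\begin{equation}\label{second}
z_i''+(p-4)z_iz_i'+(p-2)z_i(\lambda^2-z_i^2)=\sum_jn_{ij}(z_i-z_j).
\end{equation}

We compare $z_i$ with scalar solutions. For $E\geq0$, let $W_E$ be the even solution of $-W''+\lambda^2W=W^{p-1}$ with $W(0)>0$ and
$$(W')^2-\lambda^2W^2+\frac2pW^p=E.$$
We consider it on the maximal interval $I_E\ni0$ where it is positive. The function $Z_E=-W_E'/W_E$ solves \eqref{second} with zero right-hand side, and
$$Z_E'=\frac E{W_E^2}+\frac{p-2}pW_E^{p-2}>0.$$
If $E>0$, then $I_E$ is bounded and $Z_E$ maps it onto $\R$. If $E=0$, then $I_0=\R$ and
$$W_0(t)=\Big(\frac{p\lambda^2}2\Big)^{\frac1{p-2}}\Big(\cosh\frac{(p-2)\lambda t}2\Big)^{-\frac2{p-2}},\qquad Z_0(t)=\lambda\tanh\frac{(p-2)\lambda t}2.$$
Since $|z_i|<\lambda$, we can define the \emph{phases}
$$a_i^E(t)=t-Z_E^{-1}\big(z_i(t)\big),\qquad\underline a^E=\min_ia_i^E.$$

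\begin{lem}\label{lem:phase}
For each $E\geq0$ the phases $a_i=a_i^E$ solve a system
\begin{equation}\label{phase}
a_i''+b_ia_i'=\sum_jc_{ij}(a_i-a_j)\qquad\text{in }\R,
\end{equation}
with continuous coefficients and $c_{ij}\geq0$. Moreover:
\begin{itemize}
\item[(i)] if $\underline a^E$ attains its infimum over an open interval, then all the $a_i$ equal the same constant in that interval;
\item[(ii)] if $E=0$, then $b_i>0$ wherever $z_i<0$.
\end{itemize}
\end{lem}

\begin{proof}
Write $Z=Z_E$. Insert $z_i=Z(t-a_i)$ in \eqref{second}, subtract the equation of $Z$, and divide by $-Z'(t-a_i)$. This gives \eqref{phase} with
$$b_i=(2-a_i')\frac{Z''}{Z'}(t-a_i)+(p-4)z_i,\qquad c_{ij}=\frac{n_{ij}}{Z'(t-a_i)}\int_0^1Z'\big(t-a_i+r(a_i-a_j)\big)\,dr.$$

(i) Let $a_*$ be the infimum. The functions $\varphi_i=a_i-a_*\geq0$ satisfy
$$\varphi_i''+b_i\varphi_i'-\Big(\sum_jc_{ij}\Big)\varphi_i=-\sum_jc_{ij}\varphi_j\leq0.$$
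By the strong maximum principle, each $\varphi_i$ is either positive or identically zero in the interval. The set $I$ of indices of the second kind is not empty. The equation shows that $c_{ij}=0$, hence $\partial_jf_i(w)=0$, for $i\in I$ and $j\notin I$. By $(f_2)$, $I$ contains all indices.

(ii) For $E=0$ we have $Z'=\frac{p-2}2(\lambda^2-Z^2)$ and $Z''=-(p-2)ZZ'$. Thus $b_i=-z_i\big(p-(p-2)a_i'\big)$. The last factor is positive, because \eqref{riccati} gives
$$0<2V_i=(\lambda^2-z_i^2)\big(p-(p-2)a_i'\big).$$
This proves (ii).
\end{proof}

\begin{prop}\label{prop:sync}
Let $w$ satisfy \eqref{R} and \eqref{left}. Then $w=c\,W_0(\cdot-t_0)$ for some $t_0\in\R$ and $c\in(0,\infty)^k$.
\end{prop}

\begin{proof}
\emph{Step 1: $\underline a^0$ is nondecreasing.} Let $E>0$. Since $I_E$ is bounded, $\underline a^E(t)\to+\infty$ as $t\to+\infty$. Suppose that $\underline a^E(t_2)<\underline a^E(t_1)$ for some $t_1<t_2$. Then $\underline a^E$ attains its infimum over $(t_1,\infty)$. By Lemma \ref{lem:phase}(i) it is constant there, which is impossible. So $\underline a^E$ is nondecreasing.

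As $E\to0$, continuous dependence on the initial data gives $Z_E\to Z_0$ locally uniformly. Hence $Z_E^{-1}\to Z_0^{-1}$ pointwise in $(-\lambda,\lambda)$, and $\underline a^E\to\underline a^0$ pointwise. The claim follows.

\medskip
\noindent\emph{Step 2: $\underline a^0$ attains its infimum.} Write $a_i=a_i^0$. By definition,
$$e^{(p-2)\lambda(t-a_i)}=\frac{\lambda+z_i}{\lambda-z_i}.$$
By Proposition \ref{prop:asym} there is $T<0$ such that, in $(-\infty,T]$, every $z_i$ is negative and every $a_i$ is bounded below. So, for $\eta>0$, the function $a_i(t)-\eta t$ attains its minimum over all $i$ and $t\leq T$. If this happened at some $t<T$, we would have $a_i'=\eta$, $a_i''\geq0$ and $a_i\leq a_j$ for all $j$. By Lemma \ref{lem:phase}(ii), the left-hand side of \eqref{phase} would be positive and the right-hand side nonpositive. The minimum is therefore attained at $T$. Letting $\eta\to0$, we get $\underline a^0(t)\geq\underline a^0(T)$ for $t\leq T$. By Step 1 the same holds for $t\geq T$.

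\medskip
\noindent\emph{Step 3: Conclusion.} By Lemma \ref{lem:phase}(i), all the $a_i$ equal one constant $t_0$ in $\R$. This means that $w_i$ and $W_0(\cdot-t_0)$ have the same logarithmic derivative, for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
In the exceptional case of Theorem \ref{thm:sym} there is nothing to prove. Otherwise $u$ is radial, and Proposition \ref{prop:sync} applies to $w(t)$ or to $w(-t)$. Since $W_0$ is even, in both cases $w=c\,W_0(\cdot-t_0)$ for some $t_0$. Substituting in \eqref{R} and using the homogeneity of $f$, we find $f(c)=c$. Finally,
$$|x|^{-\frac{n-2}2}W_0(\log|x|-t_0)=\mathcal U_\mu(x)\qquad\text{with }\mu=e^{t_0},$$
so that $u=c\,\mathcal U_\mu$.
\end{proof}

\end{document}
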